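\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Sharp eigenvalue bounds]{Sharp eigenvalue bounds for Schr\"odinger operators\\ with an inhomogeneous magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Lieb--Thirring inequalities with Landau levels and with the sharp constant one for arbitrary magnetic fields and arbitrary potentials. In particular, if the field is everywhere at least $b$, then the eigenvalue moments are bounded by the semi-classical expression of the homogeneous field $b$. The inequalities hold for moments of order $\gamma\geq3$ in two dimensions and $\gamma\geq 5/2$ in three dimensions, and both thresholds are optimal. As a consequence, the magnetic Weyl formula, built from the local Landau levels of a variable field, is a non-asymptotic upper bound up to explicit corrections. The proof rests on a monotonicity property of the strong field semi-classical limit.
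\end{abstract}

\maketitle

\section{Introduction and main results}

The inequalities of Lieb and Thirring \cite{LiTh} compare moments of the negative eigenvalues of a Schr\"odinger operator with their semi-classical approximation. We consider the operator $H_A+V$, where
$$
H_A=(-i\nabla-A)^2
$$
acts on an open set $\Omega\subset\R^2$ with Dirichlet boundary conditions. The case $\Omega=\R^2$ is included. The magnetic field is $B=\partial_1A_2-\partial_2A_1$. Laptev and Weidl \cite[Theorem 3.2]{LaWe} proved that for $\gamma\geq3/2$ and every $A\in L^2_{\rm loc}$
\begin{equation}\label{eq:lw}
\Tr(H_A+V)_-^\gamma\leq(2\pi)^{-2}\iint_{\Omega\times\R^2}\left(|p|^2+V(x)\right)_-^\gamma\,dx\,dp\,,
\end{equation}
and that the analogous bound holds in every dimension. The constant in \eqref{eq:lw} is sharp, but the right side does not see the field. A magnetic field ought to improve such estimates, and the lack of a result to this effect was pointed out by Erd\H os \cite[Section 3.1]{Er2}.

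For a homogeneous field of strength $b>0$ the natural replacement for the momentum integral is the sum over Landau levels
\begin{equation}\label{eq:p}
P_\gamma(b,v)=\frac b{2\pi}\sum_{m=0}^\infty\left((2m+1)b+v\right)_-^\gamma\,.
\end{equation}
We denote by $P_\gamma(0,v)$ its limit as $b\to0$, which is the momentum integral in \eqref{eq:lw}. Frank and Olofsson \cite{FrOl} showed that for $B\equiv b$ and $\gamma\geq1$
\begin{equation}\label{eq:fo}
\Tr(H_A+V)_-^\gamma\leq\rho\int P_\gamma(b,V(x))\,dx
\end{equation}
with $\rho=3$ for all $V$, and with the semi-classical constant $\rho=1$ for harmonic oscillators. For potentials which are constant on $\Omega$ the value $\rho=1$ was obtained in \cite{FrLoWe}, following \cite{ErLoVo}. All these proofs use explicit spectral information which is lost as soon as the field varies.

This leaves two questions. Does \eqref{eq:fo} hold with $\rho=1$ for general potentials, and what remains of it for a general field? We answer both. Throughout, $A\in L^2_{\rm loc}(\Omega)$ and $B,V\in L^1_{\rm loc}(\Omega)$ are real.

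\begin{theorem}\label{main}
Let $\gamma\geq3$. For every magnetic field $B$, every potential $V$ and every number $b>0$,
\begin{equation}\label{eq:main}
\Tr(H_A+V)_-^\gamma\leq\frac b{2\pi}\sum_{m=0}^\infty\int_\Omega\big(2mb+\min\{B(x),b\}+V(x)\big)_-^\gamma\,dx\,.
\end{equation}
In particular, if $B\geq b$ on $\Omega$, then \eqref{eq:fo} holds with $\rho=1$.
\end{theorem}

The constant cannot be lowered, as one sees by taking $B\equiv b$ and $V$ constant on a large square. No smoothness, upper bound or sign of $B$ is required. If $B\geq b$, then \eqref{eq:main} improves \eqref{eq:lw}, since
\begin{equation}\label{eq:pmono}
b\mapsto P_\gamma(b,v)\quad\text{is non-increasing on }[0,\infty)\text{ for }\gamma\geq2\,;
\end{equation}
see \cite[Lemma 14]{FrOl}. Where the field drops below $b$, the only price is a downward shift of the Landau levels by the missing amount $(b-B(x))_+$.

The closest earlier result for variable fields that we know of is due to Loss and Thaller \cite{LoTh}. For $B\geq b$ they bounded the heat kernel of $H_A$ by $b/(4\pi\sinh bt)$. By the Golden--Thompson inequality this gives the analogue of \eqref{eq:main} for $\Tr e^{-t(H_A+V)}$, which is the limit $\gamma\to\infty$. Other field-dependent bounds, for operators on domains, can be found in \cite{KoWe,BEKW}. In the special case $B\equiv b$, inequality \eqref{eq:main} is itself a comparison of Golden--Thompson type, and it may also be within reach of abstract trace inequalities such as those in \cite{KuMe}. Such a comparison involves the local density of states of $H_A$, however, and for variable fields this is not at our disposal.

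\bigskip

Theorem \ref{main} refers to a single field strength $b$. The semi-classical approximation for a variable field is instead the magnetic Weyl formula $\int P_\gamma(|B(x)|,V(x))\,dx$; see \cite{CdV,ErSo}. As it stands, this is not an upper bound. Indeed, the field $B=b\sin(Nx_1)$ has a vector potential which tends to zero uniformly as $N\to\infty$, however large $b$ is. Our second result shows that a correction for the variation of the field is essentially all that is needed.

\begin{theorem}\label{local}
Let $\gamma\geq3$ and let $B$ be locally Lipschitz. For every $V$, every $\delta>0$ and every $0<\epsilon\leq1$,
\begin{equation}\label{eq:local}
\Tr(H_A+V)_-^\gamma\leq(1+\epsilon)\int_\Omega P_\gamma\left((|B|-\delta)_+\,,\ V-\frac{48\,|\nabla B|^2}{\epsilon\,\delta^2}\right)dx\,.
\end{equation}
\end{theorem}

Note that no derivative of $V$ appears. For the operator $(-i\hbar\nabla-\mu A)^2+V$ the right side becomes, after scaling,
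$$
\frac{1+\epsilon}{\hbar^2}\int_\Omega P_\gamma\left(\mu\hbar\,(|B|-\delta)_+\,,\ V-\frac{48\,\hbar^2|\nabla B|^2}{\epsilon\,\delta^2}\right)dx\,.
$$
The gradient term is of order $\hbar^2$, uniformly in $\mu$. Thus the bound reproduces the magnetic Weyl formula when $\hbar\to0$ with $\mu\hbar$ fixed, and then $\epsilon,\delta\to0$.

The main step in our proof is a deformation which connects $H_A+V$ with the strong field semi-classical limit of Lieb, Solovej and Yngvason \cite{LiSoYn,LiSoYn2}. We decrease Planck's constant and at the same time add a homogeneous field, and we show that the normalized eigenvalue moments can only increase along the way; see Theorem \ref{mono}. The idea of proving sharp bounds by monotonicity in $\hbar$ is due to Stubbe \cite{St}, who used the sum rules of Harrell and Stubbe \cite{HaSt} to obtain \eqref{eq:lw} for $\gamma\geq2$.

\subsection*{Lower moments}

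The restriction on $\gamma$ in Theorem \ref{main} is not an artifact of the method.

\begin{proposition}\label{sharp}
Let $0<\gamma<3$ and $B\equiv b>0$. Then there are a square $\Omega$ and a bounded $V$ for which \eqref{eq:main} fails.
\end{proposition}

Extending $V$ by zero gives a counterexample on $\R^2$. In particular, the optimal $\rho$ in \eqref{eq:fo} is strictly larger than one for $1\leq\gamma<3$. We do not determine its value, and our bounds do not cover the sum of the eigenvalues, $\gamma=1$.

\subsection*{The Pauli operator}

The Pauli operator is the direct sum of $H_A-B$ and $H_A+B$. Replacing $V$ by $V-B$ in \eqref{eq:main}, we obtain

\begin{corollary}\label{pauli}
Let $\gamma\geq3$ and assume that $B\leq b$ on $\Omega$ for some $b>0$. Then for every $V$
$$
\Tr(H_A-B+V)_-^\gamma\leq\frac b{2\pi}\sum_{m=0}^\infty\int_\Omega\left(2mb+V(x)\right)_-^\gamma\,dx\,.
$$
\end{corollary}

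The right side is the semi-classical expression of this spin component in the homogeneous field, so the constant is again sharp. For Lieb--Thirring inequalities for Pauli operators with variable fields, with lower exponents but without sharp constants, see \cite{Er1,So} and the survey \cite{Er2}.

\subsection*{Three dimensions}

Now let $\Omega\subset\R^3$ and $B=\curl A$. The field may vary in both strength and direction. We put
$$
\hat P_\gamma(b,v)=\frac1{2\pi}\int_\R P_\gamma(b,p^2+v)\,dp=L_\gamma\,P_{\gamma+1/2}(b,v)\,,
\qquad L_\gamma=\frac1{2\pi}\int_\R(p^2-1)_-^\gamma\,dp\,.
$$

\begin{corollary}\label{main3d}
Let $\gamma\geq5/2$. For every unit vector $e\in\R^3$ and every $b>0$,
\begin{equation}\label{eq:main3d}
\Tr(H_A+V)_-^\gamma\leq\int_\Omega\hat P_\gamma\big(b,\ V-(b-B\cdot e)_+\big)\,dx\,.
\end{equation}
If $B$ is locally Lipschitz, then \eqref{eq:local} holds with $\hat P_\gamma$ in place of $P_\gamma$. For $0<\gamma<5/2$, inequality \eqref{eq:main3d} fails in general, even if $B\equiv be$.
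\end{corollary}

\begin{proof}
We use the lifting argument of \cite{LaWe}. Let $e$ point along the $x_3$-axis. By Lemma \ref{approx} below we may assume that $\Omega$ is a finite union of axis-parallel open cubes, that $A$ is smooth on $\R^3$ and that $V$ is continuous. After a gauge transformation, $A_3=0$. Let $W(x_3)$ be the negative part of the two-dimensional Dirichlet operator $H_{A(\cdot,x_3)}+V(\cdot,x_3)$ on the slice of $\Omega$ at height $x_3$, extended by zero to $L^2(\R^2)$. This is a piecewise norm continuous family of finite rank operators, and on $C_c^\infty(\Omega)$ we have $H_A+V\geq-\partial_3^2-W(x_3)$. The operator-valued inequality of \cite{LaWe}, valid for $\gamma\geq3/2$, gives
$$
\Tr(H_A+V)_-^\gamma\leq\Tr\left(-\partial_3^2-W\right)_-^\gamma\leq L_\gamma\int_\R\Tr W(x_3)^{\gamma+1/2}\,dx_3\,.
$$
The field on the slices is $B\cdot e$, so \eqref{eq:main3d} follows from Theorem \ref{main} with exponent $\gamma+1/2$. The other two assertions are proved in Section \ref{sec:local}, together with their two-dimensional versions.
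\end{proof}

\section{Proof of Theorem \ref{main}}

If $q$ denotes the quadratic form of $H_A+V$ and $\gamma\geq1$, then by the variational principle
\begin{equation}\label{eq:var}
\Tr(H_A+V)_-^\gamma=\sup\sum_j\big(q[u_j]\big)_-^\gamma\,,
\end{equation}
with the supremum over all finite orthonormal systems in $C_c^\infty(\Omega)$. For singular coefficients we take \eqref{eq:var} as the definition of the left side. Writing $U=V-(b-B)_+$, we can state \eqref{eq:main} as
\begin{equation}\label{eq:mainu}
\Tr\big(H_A+(b-B)_++U\big)_-^\gamma\leq\int_\Omega P_\gamma(b,U(x))\,dx\,.
\end{equation}

\subsection{A monotonicity property}\label{sec:mono}

In this subsection and the next, $\Omega$ is a finite union of open squares and $A$ and $U$ are smooth and compactly supported in $\R^2$. Let $A^0(x)=\frac b2(-x_2,x_1)$. For $\hbar>0$ we define
$$
\Pi=\hbar\,(-i\nabla-A)-(\hbar^{-1}-\hbar)A^0\,,\qquad H(\hbar)=\Pi^2+\hbar^2(b-B)_++U\,,
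$$
with form domain $H^1_0(\Omega)$. Then $H(1)$ is the operator in \eqref{eq:mainu}. With $y=x/\hbar$ we have
\begin{equation}\label{eq:comm}
[y_k,\Pi_l]=i\delta_{kl}\,,\qquad[\Pi_1,\Pi_2]=i\beta\,,\qquad\text{where}\quad\beta=b+\hbar^2(B-b)\,.
\end{equation}
Hence, as $\hbar$ goes from $1$ to $0$, the effective field $\beta$ changes from $B$ to $b$.

\begin{theorem}\label{mono}
The function $\hbar\mapsto\hbar^2\Tr H(\hbar)_-^3$ is non-increasing on $(0,\infty)$.
\end{theorem}

\begin{proof}
\emph{Step 1. The derivative.}
Let $f(s)=s_-^3$ and $F(\hbar)=\hbar^2\Tr f(H(\hbar))$. The operators $H(\hbar)$ have compact resolvent and form an analytic family of type (B). Their eigenvalues and eigenfunctions can therefore be chosen analytically in $\hbar$ \cite[Chapter VII, \S4]{Ka}, and locally in $\hbar$ only finitely many eigenvalues contribute to $F$. We have $\hbar\,\partial_\hbar\Pi=\Pi+2\hbar^{-1}A^0$ and consequently, in the sense of forms,
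$$
\tfrac\hbar2\,\partial_\hbar H=\Pi^2+bL+\hbar^2(b-B)_+\,,\qquad\text{where}\quad L=y_1\Pi_2-y_2\Pi_1\,.
$$
Fix $\hbar$ and let $(u_j)$ be an orthonormal basis of eigenfunctions of $H=H(\hbar)$ with eigenvalues $\lambda_j$. For a quadratic form $X$ and a function $g$ vanishing on $[0,\infty)$ we write $\langle X\rangle_j=\langle u_j,Xu_j\rangle$ and $\Tr g(H)X=\sum_jg(\lambda_j)\langle X\rangle_j$. The Feynman--Hellmann formula gives
\begin{equation}\label{eq:deriv}
\frac{F'(\hbar)}{2\hbar}=\Tr f(H)+\Tr f'(H)\left(\Pi^2+bL\right)+\Tr f'(H)(b-\beta)_+\,.
\end{equation}

\emph{Step 2. Sum rules.}
Put $y_\pm=y_1\pm iy_2$ and $\Pi_\pm=\Pi_1\pm i\Pi_2$. The functions $y_\pm u_j$ belong to $H_0^1(\Omega)$, and by \eqref{eq:comm}
$$
(H-\lambda_j)\,y_\pm u_j=-2i\,\Pi_\pm u_j\,.
$$
In particular, they belong to the operator domain of $H$. Moreover,
\begin{equation}\label{eq:moments}
\begin{split}
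\|y_+u_j\|^2&=\|y_-u_j\|^2\,,\\
\langle y_\pm u_j,(H-\lambda_j)y_\pm u_j\rangle&=2\left(1\pm\langle L\rangle_j\right),\\
\|(H-\lambda_j)y_\pm u_j\|^2&=4\,\langle\Pi^2\mp\beta\rangle_j\,.
\end{split}
\end{equation}
For the second identity we used that its left side is real, that $y_\mp\Pi_\pm=y\cdot\Pi\pm iL$, and that $\operatorname{Im}\langle y\cdot\Pi\rangle_j=1$. The third one follows from $\Pi_\mp\Pi_\pm=\Pi^2\mp\beta$.

We introduce the non-negative weights
$$
m_{jk}=\tfrac14|\langle u_k,y_-u_j\rangle|^2=\tfrac14|\langle u_j,y_+u_k\rangle|^2\,.
$$
Because of the magnetic field they need not be symmetric in $j$ and $k$. For a function $K(s,t)$ we write
$$
\M[K]=\sum_{j,k}m_{jk}\,K(\lambda_j,\lambda_k)\,,
$$
and we abbreviate $\omega=t-s$. By Parseval's identity, the lower signs in \eqref{eq:moments} compute the sums of $m_{jk}(\lambda_k-\lambda_j)^n$ over $k$ for $n=0,1,2$, and the upper signs compute those of $m_{kj}(\lambda_k-\lambda_j)^n$. For every $g$ vanishing on $[0,\infty)$ we thus obtain
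\begin{align}
\M\left[g(s)-g(t)\right]&=0\,,\label{eq:s0}\\
\M\left[\omega\,(g(s)-g(t))\right]&=\Tr g(H)\,,\label{eq:s1}\\
\M\left[\omega\,(g(s)+g(t))\right]&=-\Tr g(H)L\,,\label{eq:s2}\\
\M\left[\omega^2(g(s)+g(t))\right]&=2\Tr g(H)\Pi^2\,,\label{eq:s3}\\
\M\left[\omega^2(g(s)-g(t))\right]&=2\Tr g(H)\beta\,.\label{eq:s4}
\end{align}
All these sums converge absolutely, since only finitely many $\lambda_j$ are negative and $\sum_k(1+\lambda_k^2)(m_{jk}+m_{kj})<\infty$ for each $j$. Identities \eqref{eq:s1} and \eqref{eq:s3} are the sum rules used in \cite{HaSt,St}, and formulas of the type \eqref{eq:s2} are familiar from the theory of orbital magnetization.

\emph{Step 3. Conclusion.}
Let $h$ be any function vanishing on $[0,\infty)$. From \eqref{eq:s0}--\eqref{eq:s4} we get
\begin{align*}
\Tr f(H)&=\M\left[(\omega-2b)\,(f(s)-f(t))\right],\\
\Tr f'(H)\left(\Pi^2+bL\right)&=\M\left[\tfrac12\,\omega\,(\omega-2b)\,(f'(s)+f'(t))\right],\\
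2\Tr h(H)(\beta-b)&=\M\left[\omega\,(\omega-2b)\,(h(s)-h(t))\right].
\end{align*}
All three expressions contain the factor $\omega-2b$, which vanishes for transitions between neighboring Landau levels. The terms with $\omega=0$ vanish as well. Adding the three identities, we find
\begin{equation}\label{eq:identity}
\begin{split}
&\Tr f(H)+\Tr f'(H)\left(\Pi^2+bL\right)+2\Tr h(H)(\beta-b)\\
&\qquad=\M\left[\omega\,(\omega-2b)\left(\frac{f'(s)+f'(t)}2-\frac{f(t)-f(s)}{t-s}+h(s)-h(t)\right)\right].
\end{split}
\end{equation}
We choose $h(s)=\eta(-s)$, with $\eta$ from Lemma \ref{scalar} below for $\ell=2b$. By that lemma, applied with $\sigma=-s$ and $\tau=-t$, the right side of \eqref{eq:identity} is non-positive, and $0\leq2h\leq-f'$. Inserting this into \eqref{eq:deriv}, we obtain
\begin{align*}
\frac{F'(\hbar)}{2\hbar}&\leq2\Tr h(H)(b-\beta)+\Tr f'(H)(b-\beta)_+\\
&\leq\Tr\big(2h(H)+f'(H)\big)(b-\beta)_+\leq0\,.
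\end{align*}
This proves the theorem, given the lemma.
\end{proof}

We denote the fractional part of $u$ by $\{u\}$.

\begin{lemma}\label{scalar}
Let $\ell>0$ and define, for real $\sigma\neq\tau$,
$$
\eta(\sigma)=3\ell\int_0^{\sigma_+}\{u/\ell\}\left(1-\{u/\ell\}\right)du\,,\qquad
E(\sigma,\tau)=\frac32\left(\sigma_+^2+\tau_+^2\right)-\frac{\sigma_+^3-\tau_+^3}{\sigma-\tau}\,.
$$
Then $0\leq2\eta(\sigma)\leq3\sigma_+^2$ and, with $\omega=\sigma-\tau$,
\begin{equation}\label{eq:scalar}
\omega\,(\omega-\ell)\,\big(E(\sigma,\tau)-\eta(\sigma)+\eta(\tau)\big)\geq0\,.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may assume that $\ell=1$. The function $w(u)=3\{u\}(1-\{u\})$ satisfies $0\leq w(u)\leq3u$ for $u\geq0$. This gives the first assertion and shows that $\eta$ is non-decreasing. For $0\leq\sigma\leq1$ we have $\eta(\sigma)=\frac32\sigma^2-\sigma^3$.

We claim that for every interval $I$
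\begin{equation}\label{eq:interval}
\int_Iw\,du\geq\frac{|I|^2}2\quad\text{if }|I|\leq1\,,\qquad\qquad\int_Iw\,du\leq\frac{|I|^2}2\quad\text{if }|I|\geq1\,.
\end{equation}
Indeed, $w(u)$ is an increasing function of $\dist(u,\Z)$. Hence for $|I|=r\leq1$ the integral is at least $2\eta(r/2)=\frac34r^2-\frac14r^3\geq\frac12r^2$. The integral over a full period is $\frac12$. Passing to the complement of $I$ in a period, we see that the integral over $I$ is also at most $\frac12-\frac12(1-r)^2\leq r$. If $|I|=N+r$ with an integer $N\geq1$, the integral is therefore at most $\frac N2+r\leq\frac12(N+r)^2$. This proves \eqref{eq:interval}.

The function $E$ is symmetric, and for $\sigma>\tau$ it is given by
$$
E(\sigma,\tau)=
\begin{cases}
0&\text{if }\sigma\leq0\,,\\
\frac32\sigma^2-\sigma^3/\omega&\text{if }\tau<0<\sigma\,,\\
\frac12\omega^2&\text{if }\tau\geq0\,.
\end{cases}
$$
In the second case $\omega\geq\sigma$, and so $E\geq\frac12\sigma^2$. Thus $E\geq0$ everywhere. Since $\eta$ is non-decreasing, this proves \eqref{eq:scalar} for $\omega<0$.

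Now let $\omega>0$. If $\sigma\leq0$, there is nothing to prove. If $\tau\geq0$, then \eqref{eq:scalar} is \eqref{eq:interval} with $I=[\tau,\sigma]$. It remains to treat $\tau<0<\sigma$, in which case $\eta(\tau)=0$. If $\sigma\leq1$, then $E-\eta(\sigma)=\sigma^3(\omega-1)/\omega$, which has the required sign. If $\sigma>1$, then $\omega>1$, and $E\geq\frac12\sigma^2\geq\eta(\sigma)$ by \eqref{eq:interval} with $I=[0,\sigma]$.
\end{proof}

\subsection{The semi-classical limit}

We record a standard localization argument in a form which will be used twice. Let
$$
q[u]=\int\left(c\,|(-i\nabla-\mathcal A)u|^2+\mathcal V|u|^2\right)dx\,,\qquad c>0\,.
$$
Let $\chi_t$, $t\in\R^\nu$, be bounded, real, locally Lipschitz functions with $\int\chi_t^2\,dt\equiv1$, and assume that $\Phi=c\int|\nabla\chi_t|^2\,dt$ is locally bounded. We put $\tilde q[u]=q[u]-\int\Phi|u|^2\,dx$.

\begin{lemma}\label{ims}
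Let $f\geq0$ be convex and non-increasing, and let $(u_j)$ be a finite orthonormal system of compactly supported functions in the form domain. Assume that for each $t$ there is a self-adjoint, lower semi-bounded operator $K_t$ in a closed subspace of $L^2$, whose form is defined and at most $\tilde q$ on each $\chi_tu_j$. If $M$ is measurable and $M(t)\geq\Tr\chi_tf(K_t)\chi_t$, then
$$
\sum_jf(q[u_j])\leq\int M(t)\,dt\,.
$$
The integral may be restricted to those $t$ for which some $\chi_tu_j$ is non-zero.
\end{lemma}

\begin{proof}
The IMS formula states that $q[u_j]=\int\tilde q[\chi_tu_j]\,dt$. Since $\|\chi_tu_j\|^2\,dt$ is a probability measure, Jensen's inequality gives
$$
f(q[u_j])\leq\int\|\chi_tu_j\|^2\,f\left(\frac{\tilde q[\chi_tu_j]}{\|\chi_tu_j\|^2}\right)dt\,.
$$
By the monotonicity of $f$ and Jensen's inequality for the spectral measure of $K_t$, the integrand is at most $\langle\chi_tu_j,f(K_t)\chi_tu_j\rangle$. By Bessel's inequality the sum of these terms over $j$ is at most $M(t)$.
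\end{proof}

\begin{lemma}\label{limit}
One has
$$
\limsup_{\hbar\to0}\,\hbar^2\Tr H(\hbar)_-^3\leq\int_\Omega P_3(b,U(x))\,dx\,.
$$
\end{lemma}

\begin{proof}
Let $0<\hbar<1$, and let $C$ denote constants independent of $\hbar$. We have $\Pi=\Pi^0-\hbar(A-A^0)$ with $\Pi^0=-i\hbar\nabla-\hbar^{-1}A^0$. Since $A-A^0$ is bounded on $\Omega$, the form of $H(\hbar)$ is bounded from below by
$$
q[u]=(1-\hbar)\|\Pi^0u\|^2+\int(U-C\hbar)|u|^2\,dx\,.
$$
Let $\chi$ be smooth, real and supported in the unit disc, with $\int\chi^2\,dx=1$, and put $\chi_t(x)=\hbar^{-1/2}\chi(\hbar^{-1/2}(x-t))$ for $t\in\R^2$. Then $\Phi\leq C\hbar$, and $U\geq U(t)-C\sqrt\hbar$ on the support of $\chi_t$. We may therefore apply Lemma \ref{ims} to the eigenfunctions of $H(\hbar)$ with negative eigenvalues, extended by zero, and to the operators
$$
K_t=(1-\hbar)(\Pi^0)^2+U(t)-C\sqrt\hbar\qquad\text{in }L^2(\R^2)\,.
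$$
The spectrum of $(\Pi^0)^2$ consists of the Landau levels $(2m+1)b$, and the integral kernel of each of the corresponding projections equals $b/(2\pi\hbar^2)$ on the diagonal. Hence
$$
\hbar^2\Tr H(\hbar)_-^3\leq\frac b{2\pi}\sum_{m=0}^\infty\int_{\{\dist(t,\Omega)<\sqrt\hbar\}}\left((1-\hbar)(2m+1)b+U(t)-C\sqrt\hbar\right)_-^3dt\,.
$$
As $\partial\Omega$ has measure zero, the assertion follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first remove the regularity assumptions. In three dimensions the next lemma refers to \eqref{eq:mainu} with $B\cdot e$ and $\hat P_\gamma$ in place of $B$ and $P_\gamma$, which is \eqref{eq:main3d}.

\begin{lemma}\label{approx}
Let $d\in\{2,3\}$ and $\gamma\geq1$. It suffices to prove \eqref{eq:mainu} when $\Omega$ is a finite union of axis-parallel open cubes and $A,U\in C_c^\infty(\R^d)$.
\end{lemma}

\begin{proof}
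Let $(u_j)$ be a finite orthonormal system in $C_c^\infty(\Omega)$. Choose a finite union of open cubes $\Omega'$ which contains the supports of the $u_j$ and whose closure lies in $\Omega$. Set $A$ and $U$ equal to zero outside a compact neighborhood of $\overline{\Omega'}$ in $\Omega$, and convolve them with a non-negative approximate identity. For the resulting sequences we have $A_n\to A$ in $L^2(\Omega')$, and $B_n\to B$ and $U_n\to U$ in $L^1(\Omega')$. The corresponding forms therefore satisfy $q_n[u_j]\to q[u_j]$ for each $j$. Since $P_\gamma(b,\cdot)$ is convex and non-negative, Jensen's inequality shows that for large $n$
$$
\sum_j\big(q_n[u_j]\big)_-^\gamma\leq\int_{\Omega'}P_\gamma(b,U_n)\,dx\leq\int_\Omega P_\gamma(b,U)\,dx\,.
$$
We let $n\to\infty$ and use \eqref{eq:var}.
\end{proof}

We may thus work in the setting of Subsection \ref{sec:mono}. By Theorem \ref{mono} and Lemma \ref{limit},
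$$
\Tr H(1)_-^3\leq\lim_{\hbar\to0}\hbar^2\Tr H(\hbar)_-^3\leq\int_\Omega P_3(b,U(x))\,dx\,.
$$
Hence \eqref{eq:mainu} holds for $\gamma=3$ and all $\Omega$, $A$ and $U$. For $\gamma>3$ we argue as Aizenman and Lieb \cite{AiLi}. There is a constant $c_\gamma>0$ such that
$$
s_-^\gamma=c_\gamma\int_0^\infty(s+r)_-^3\,r^{\gamma-4}\,dr\qquad\text{for all }s\in\R\,.
$$
We apply the case $\gamma=3$ to $U+r$ and integrate in $r$. This proves Theorem \ref{main}.
\qed

\section{Proof of Theorem \ref{local} and Proposition \ref{sharp}}\label{sec:local}

We treat the dimensions $d=2$ and $d=3$ together. If $d=3$, then $P_\gamma$ is to be read as $\hat P_\gamma$.

\subsection{Proof of Theorem \ref{local}}

Let $\gamma\geq3$ if $d=2$ and $\gamma\geq5/2$ if $d=3$. The field takes values in $\R^\nu$, where $\nu=1$ or $\nu=3$, respectively, and $|\nabla B|$ is the Hilbert--Schmidt norm of its derivative. We shall localize according to the value of $B$.

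Let $D$ be the open ball of radius $\delta/2$ around the origin in $\R^\nu$, and let $\theta=\epsilon/(2\nu)$. We put
$$
\chi(t)=\alpha\min\left\{1,\ \theta^{-1}\left(1-2|t|/\delta\right)_+\right\},
$$
where $\alpha>0$ is such that $\int\chi^2\,dt=1$. Then
$$
\alpha^2|D|\leq(1-\theta)^{-\nu}\leq1+\epsilon\,,\qquad\int|\nabla\chi|^2\,dt\leq\frac{4\nu\,\alpha^2|D|}{\theta\,\delta^2}\,.
$$
Let $\chi_t(x)=\chi(B(x)-t)$. Since $\chi$ is radial,
$$
\Phi=\int|\nabla\chi_t|^2\,dt=\frac{|\nabla B|^2}\nu\int|\nabla\chi|^2\,dt\leq\frac{48\,|\nabla B|^2}{\epsilon\,\delta^2}\,.
$$
The function $\chi_t$ vanishes outside the open set $\Omega_t=\{x\in\Omega:\ |B(x)-t|<\delta/2\}$.

Let $(u_j)$ be a finite orthonormal system in $C_c^\infty(\Omega)$, and let $K_t$ be the operator defined by the form of $H_A+V-\Phi$ on the finite-dimensional space spanned by the $\chi_tu_j$. These functions can be approximated in the form sense by functions in $C_c^\infty(\Omega_t)$, by replacing $\chi_t$ with $(\chi_t-r)_+$ for small $r>0$ and mollifying. By \eqref{eq:var}, therefore,
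$$
\Tr\chi_t(K_t)_-^\gamma\chi_t\leq\alpha^2\Tr(K_t)_-^\gamma\leq\alpha^2\Tr_{L^2(\Omega_t)}(H_A+V-\Phi)_-^\gamma\,.
$$

Put $b_t=(|t|-\delta/2)_+$. If $b_t>0$, then $B\cdot t/|t|\geq b_t$ on $\Omega_t$, and we apply \eqref{eq:main} or \eqref{eq:main3d} with $b=b_t$. (If $d=2$ and $t<0$, we first reverse the sign of the field by complex conjugation.) If $b_t=0$, we apply \eqref{eq:lw} or its three-dimensional version. Since $b_t\geq(|B|-\delta)_+$ on $\Omega_t$, we obtain in either case, using \eqref{eq:pmono},
$$
\Tr\chi_t(K_t)_-^\gamma\chi_t\leq\alpha^2\int_{\Omega_t}P_\gamma\big((|B|-\delta)_+,V-\Phi\big)\,dx\,.
$$
For each $x\in\Omega$ the set of $t$ with $x\in\Omega_t$ has measure $|D|$. Lemma \ref{ims} now gives
$$
\sum_j\big(q[u_j]\big)_-^\gamma\leq(1+\epsilon)\int_\Omega P_\gamma\big((|B|-\delta)_+,V-\Phi\big)\,dx\,,
$$
where $q$ is the form of $H_A+V$. In view of \eqref{eq:var} and the bound on $\Phi$, this proves \eqref{eq:local}.
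\qed

\subsection{Proof of Proposition \ref{sharp}}

Let $\kappa=\gamma$ and $c=b/(2\pi)$ if $d=2$, and let $\kappa=\gamma+1/2$ and $c=L_\gamma b/(2\pi)$ if $d=3$. In the latter case the field points along the $x_3$-axis. By assumption $0<\kappa<3$, so we can choose a number $a>0$ with
\begin{equation}\label{eq:a}
\kappa-1<a/b<2\,.
\end{equation}
We consider the periodic potential
$$
V(x)=-b-a+\epsilon\cos(kx_1)
$$
with $k>0$ and $0<\epsilon<\min\{a,2b-a\}$. Only the lowest Landau level contributes to $P_\gamma(b,V)$, and the mean value of this function is
\begin{equation}\label{eq:meanp}
c\left(a^\kappa+\tfrac14\kappa(\kappa-1)a^{\kappa-2}\epsilon^2+O(\epsilon^3)\right).
\end{equation}

Let $\Omega$ be a cube whose side length tends to infinity. Then $|\Omega|^{-1}\Tr(H_A+V)_-^\gamma$ converges to the corresponding trace per unit volume of the operator on $\R^d$; see \cite{DoIwMi}. In the gauge $A_2=bx_1$, with the other components equal to zero, a partial Fourier transform reduces the latter operator to the family
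$$
-\frac{d^2}{dx^2}+b^2x^2+\epsilon\cos k(x+X)\qquad\text{in }L^2(\R)\,,\quad X\in\R\,.
$$
If $\lambda(X)$ denotes its lowest eigenvalue, the trace per unit volume is at least $c$ times the mean value of $(a+b-\lambda(X))^\kappa$ over $X$.

Let $\varphi_0$ and $\varphi_1$ be the first two normalized eigenfunctions for $\epsilon=0$, with eigenvalues $b$ and $3b$, and let $r=k^2/(2b)$. Then
\begin{align*}
\langle\varphi_0,\cos k(\cdot+X)\,\varphi_0\rangle&=e^{-r/2}\cos kX\,,\\
|\langle\varphi_1,\cos k(\cdot+X)\,\varphi_0\rangle|^2&=re^{-r}\sin^2kX\,.
\end{align*}
All terms in the second order correction to a lowest eigenvalue are non-positive. Keeping only the one which involves $\varphi_1$, we obtain, uniformly in $X$,
$$
\lambda(X)\leq b+\epsilon\,e^{-r/2}\cos kX-\frac{\epsilon^2}{2b}\,re^{-r}\sin^2kX+O(\epsilon^3)\,.
$$
Consequently, the trace per unit volume exceeds \eqref{eq:meanp} by at least
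$$
\frac{c\,\kappa\,a^{\kappa-2}}4\left(\frac ab\,re^{-r}-(\kappa-1)\left(1-e^{-r}\right)\right)\epsilon^2+O(\epsilon^3)\,.
$$
The expression in parentheses equals $(a/b-\kappa+1)\,r+O(r^2)$, which is positive for small $r$ by \eqref{eq:a}. We fix $k$ accordingly, then take $\epsilon$ small, and finally take the cube large. This gives the desired counterexample.
\qed

\end{document}
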